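\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Fr}{\operatorname{Fr}}

\begin{document}
\title[Elements of order $p^s$ in the space Cremona group]{On elements of order $p^s$ in the space Cremona group over a field of characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that over a field of characteristic $p\ge 5$ the largest power of $p$ which occurs as the order of a birational transformation of $\bbP^3$ is $p^3$. This settles Dolgachev's conjecture in dimension three in every characteristic other than $2$ and $3$. In the same characteristics we extend his bound for the plane to all surfaces with trivial Albanese variety and $p_g\le 1$.
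\end{abstract}

\maketitle

\section{Introduction}
Let $k$ be a field of characteristic $p>0$. The translation by $1$ on the Witt vectors of length $n$ is an element of order $p^n$ in the Cremona group $\Cr_n(k)$. Answering a question of Serre, Dolgachev proved that $\Cr_2(k)$ has no element of order $p^3$ (\cite{D1}, Theorem 1). He then conjectured that $\Cr_n(k)$ has no element of order $p^{n+1}$ (see \cite{D2}). An analogue for infinitesimal group schemes was studied by Gouthier \cite{Go}. We know of no published case of the conjecture itself with $n\ge 3$.

Our Main Theorem is the case $n=3$, $p\ge 5$.

\begin{theorem}\label{main}
Let $k$ be a field of characteristic $p\ge 5$. The group $\Cr_3(k)$ contains an element of order $p^s$ if and only if $s\le 3$.
\end{theorem}

For the upper bound we may extend the ground field. So from now on \emph{$k$ is algebraically closed of characteristic $p\ge 5$}. We prove a more general statement, which applies in particular to all stably rational threefolds.

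\begin{theorem}\label{src}
A smooth projective separably rationally connected threefold $X$ with $H^2(X,\calO_X)=0$ has no birational automorphism of order $p^4$.
\end{theorem}

On the way we weaken the hypothesis of rationality in dimension two.

\begin{theorem}\label{surf}
A smooth projective surface with trivial Albanese variety and $p_g\le 1$ has no birational automorphism of order $p^3$.
\end{theorem}

The proof in \cite{D1} goes through the list of minimal rational surfaces. We use its result, but no classification of threefolds. As in the classical method of successive adjoints, we take an invariant pencil of least degree; its generic member has $p_g\le 1$. Such a surface admits an automorphism of order $p^3$ only if it is geometrically ruled or abelian. It is defined over an imperfect field and need not be smooth, and in Section \ref{imperfect} we control this by an inequality for $\chi(\calO)$. Pencils of abelian surfaces are excluded in Section \ref{abelian} by estimating a height. Our arguments do not settle the conjecture for $n=3$ and $p=2,3$, nor for $n\ge 4$.

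\section{Invariant pencils}
Every projective threefold has a projective resolution which is an isomorphism over the smooth locus \cite{CP}, and the groups $H^i(X,\calO_X)$ are birational invariants of smooth projective varieties \cite{CR}.

We recall some properties of a smooth projective separably rationally connected variety $X$ (see \cite{Ko}, II.3 and IV.3). It contains very free rational curves $C$, and $K_X\cdot C<0$. A general deformation of $C$ avoids a given subset of codimension two and passes through a general point in a general direction. Separable rational connectedness is inherited under separable dominant rational maps, and a surface with this property is rational. By a theorem of Koll\'ar, $X$ is simply connected (\cite{De}, Corollaire 3.6). Finally, $k(X)$ satisfies the following condition on a field containing $k$:
\begin{itemize}
\item[$(*)$] it contains no function field of a curve of positive genus over $k$.
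\end{itemize}
This condition passes to subfields and to purely inseparable extensions.

\begin{proposition}\label{pencil}
Let $X$ be as in Theorem \ref{src} and let $\sigma$ be a birational automorphism of $X$ whose order is a power of $p$. There exists $t\in k(X)\setminus k$ such that $\sigma(t)-t\in k$ and $k(X)$ is the function field of a regular projective geometrically integral surface $Z$ over $k(t)$ with $h^0(Z,\omega_Z)\le 1$.
\end{proposition}

\begin{proof}
Call $t\in k(X)\setminus k$ admissible if $\sigma(t)-t\in k$; for example, nonconstant invariant functions are admissible. Fix an irreducible family of very free curves, containing all small deformations of its members, and let $\deg t$ be the degree of $t$ on its general member $C$. Choose an admissible $t$ of least degree. By $(*)$ the algebraic closure of $k(t)$ in $k(X)$ is a field $k(t')$. It is stable under $\sigma$, and we can choose $t'$ admissible. Since $\deg t'\le \deg t$, we may assume $t=t'$.

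Replace $X$ by a smooth model dominating it on which $t$ defines a morphism $f:X\to\bbP^1$. This does not change $K_X\cdot C$. Let $F=f^*(\infty)$. The generic fibre $Z$ of $f$ is regular, and it is geometrically integral by \cite{Ba}, Lemma 7.2. The bundle $f_*\omega_X=\bigoplus\calO(a_i)$ has rank $h^0(\omega_Z)$, and
$$H^1(\bbP^1,f_*\omega_X)\subset H^1(X,\omega_X)=H^2(X,\calO_X)^*=0.$$
So all $a_i\ge -1$, and $V=H^0(X,\omega_X(F))$ has dimension at least $h^0(\omega_Z)$.

The space $V$ consists of the rational $3$-forms $\eta$ with $\ord_E\eta\ge\min(0,\ord_Et)$ for all prime divisors $E$ on all smooth projective models. Hence $\sigma$ acts on $V$, and the action is unipotent. If $\dim V\ge 2$, we find independent $\eta_0,\eta_1\in V$ with $\sigma\eta_0=\eta_0$ and $\sigma\eta_1-\eta_1\in k\eta_0$. Then $\eta_1/\eta_0$ is admissible and
$$\deg(\eta_1/\eta_0)\le (K_X+F)\cdot C<F\cdot C=\deg t,$$
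a contradiction.
\end{proof}

\section{Surfaces of geometric genus $\le 1$}
A unipotent matrix $U$ of size at most $p^r$ satisfies $U^{p^r}=1$. In particular, a curve of genus $0$ has no automorphism of order $p^2$. The same holds in genus $2$, as one sees from the canonical double cover. In genus $1$ we use Igusa curves, as Ito and Liedtke do in \cite{IL}, Theorem 1.1.

\begin{lemma}\label{igusa}
Let $T$ be a smooth projective curve of genus $1$ over a field $L\supset k$. If $L(T)$ satisfies $(*)$, then $T$ has no $L$-automorphism of order $p^2$.
\end{lemma}

\begin{proof}
Since $p\ge 5$, such an automorphism is the translation by a point $P\in J(L)$ of order $p^2$, where $J$ is the Jacobian of $T$. If $j(J)\notin k$, the function field of the Igusa curve of level $p^2$ embeds in the perfect closure of $L$. This curve has positive genus because $p^2>11$ (see \cite{Ig}, \cite{IL}), which contradicts $(*)$.

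Otherwise $J$ is the twist of an elliptic curve $J_0$ over $k$ by a cocycle with values in $\Aut(J_0,0)$. These values fix a point of order $p^2$, whereas $\deg(1-u)\le 4$ for every automorphism $u$. So $J=J_0\otimes L$. A divisor of positive degree on $T$ defines a nonconstant map $T\to J$. Hence $k(J_0)\subset L(T)$, again contradicting $(*)$.
\end{proof}

We denote by $q(S)$ the dimension of the Albanese variety of a smooth projective surface $S$. It satisfies
\begin{equation}\label{q}
q\le h^1(\calO_S)=1+p_g-\chi(\calO_S).
\end{equation}

\begin{lemma}\label{general}
A minimal surface $S$ of general type with $p_g\le 1$ over an algebraically closed field of characteristic $p\ge5$ has no automorphism $\rho$ of order $p^3$.
\end{lemma}

\begin{proof}
By Gu's theorem \cite{Gu}, $\chi=\chi(\calO_S)>0$. So by \eqref{q} either $\chi=2$, $q=0$, or $\chi=1$, $q\le 1$. Noether's formula $K_S^2=12\chi-(2-4q+b_2)$ gives $K_S^2\le 21$. By Ekedahl's theorem \cite{Ek}, the system $|5K_S|$ is birational, and
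$$P_m=h^0(mK_S)=\chi+\tfrac12m(m-1)K_S^2,\qquad m\ge 2.$$
Take $m=5$ if $K_S^2\le 2$, take $m=3$ if $3\le K_S^2\le 7$, and take $m=2$ if $K_S^2\ge 8$. In all cases $P_m\le 23<p^2$, so $\rho^{p^2}$ acts trivially on $H^0(mK_S)$. This rules out $m=5$.

If the image of the $m$-canonical map is a surface, the map has degree at least $p$, and
$$m^2K_S^2\ge p(P_m-2)\ge \tfrac52m(m-1)K_S^2-5 .$$
This is false for $m=3$, and it is false for $m=2$ since then $K_S^2\ge 8$.

Thus the image is a curve, and the moving part of $|mK_S|$ is numerically $a\Gamma$, where $\Gamma$ is an integral curve moving in a pencil and $a\ge P_m-1\ge\frac12m(m-1)K_S^2$. Therefore $0<K_S\cdot\Gamma\le 2/(m-1)$. The Hodge index theorem gives $\Gamma^2=0$, so $K_S\cdot\Gamma$ is even. Hence $m=2$, $K_S\cdot\Gamma=2$ and $a=P_2-1$. The last equality shows that the base of the pencil is a rational normal curve. So $\rho^p$ acts trivially on the base, and with order $p^2$ on the geometric generic fibre, an integral curve of arithmetic genus $2$. Its normalization must then have genus $1$. But $\rho^p$ fixes the one or two points lying over the singular point, which is impossible for $p\ge 5$.
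\end{proof}

\begin{proposition}\label{two}
Let $S$ be a smooth projective geometrically integral surface over a perfect field $\Lambda\supset k$. Assume that $p_g(S)\le 1$, that $\Lambda(S)$ satisfies $(*)$, and that $S$ has a birational $\Lambda$-automorphism $\rho$ of order $p^3$. Then one of the following holds over $\bar\Lambda$:
\begin{itemize}
\item[(i)] $S$ is ruled over a curve of genus $\ge 2$;
\item[(ii)] $S$ is birational to an abelian surface with no Galois-stable elliptic subgroup, and $\rho$ is a translation.
\end{itemize}
\end{proposition}

\begin{proof}
First, $\rho$ cannot preserve a fibration $S\dashrightarrow B$ over $\Lambda$ whose generic fibre is smooth of genus $1$. Indeed, an elliptic surface has $\chi(\calO)\ge 0$, so $g(B)\le 2$ by \eqref{q}. By Lemma \ref{igusa} and the remarks before it, $\rho^p$ acts trivially on $B$. Then it acts on the generic fibre with order $p^2$, contrary to the same lemma.

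Now we go through the classification of surfaces. Since $p\ge5$, there are no quasi-elliptic fibrations. So the previous paragraph excludes Kodaira dimension $1$, and it excludes bielliptic surfaces by means of the Albanese map. Lemma \ref{general} excludes general type. An automorphism of finite order of a K3 surface in characteristic $p\ge 5$ has order at most $66$ \cite{Ke}. This excludes K3 surfaces and, by lifting to the K3 cover, Enriques surfaces. Rational surfaces are excluded by \cite{D1}, Theorem 1.

If $S$ is ruled over a curve $B$ of positive genus, the kernel of the action of $\la\rho\ra$ on $B$ has order at most $p$. So $B$ has an automorphism of order $p^2$, and $g(B)\ne1$ by Lemma \ref{igusa}.

It remains to consider abelian surfaces. The linear part $u$ of $\rho$ has an integral characteristic polynomial of degree $4$. If $u\ne 1$, then $p=5$ and $1+u+\dots+u^4=0$, whence $\rho^5=1$. So $\rho$ is a translation. A Galois-stable elliptic subgroup would give a fibration of the kind excluded above.
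\end{proof}

In both cases $q(S)\ge 2$. Taking $\Lambda=k$ we obtain Theorem \ref{surf}.

\section{Regular surfaces over $k(t)$}\label{imperfect}
Put $\kappa=k(t)$ and $\kappa_i=k(t^{1/p^i})$. In this section $Z$ is a regular projective geometrically integral surface over $\kappa$, and $S$ is a resolution of $Z_{\bar\kappa}$. Euler characteristics and intersection numbers of a variety are computed over its own field of constants.

All regular projective models of $Z$ have the same $\chi(\calO)$. If $K_Z$ is pseudo-effective, one of them has nef canonical class. Otherwise $Z$ contracts to a regular Mori fibre space (see \cite{Ta}).

\begin{lemma}\label{alb}
There is a morphism $\alpha$ from $Z$ to a torsor under an abelian variety over $\kappa$ which induces on $S$ the Albanese map followed by a purely inseparable isogeny. In particular, $h^1(\calO_Z)\ge q(S)$.
\end{lemma}

\begin{proof}
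The Albanese torsor of $S$ and the Albanese map are defined over some $\kappa_i$. Composing with the $i$-th power of Frobenius, we get a rational map $\alpha:Z\dashrightarrow T$ over $\kappa$. It is resolved by blowing up closed points, and the exceptional curves are projective lines over fields, so they are contracted. Thus $\alpha$ is a morphism. The map $\Pic^0(T_{\bar\kappa})\to\Pic^0(S)$ has finite kernel and factors through $\Pic^0(Z_{\bar\kappa})$, whose tangent space has dimension $h^1(\calO_Z)$.
\end{proof}

Suppose that $S$ is ruled over a curve of genus $g\ge 1$. The Stein factorization of $\alpha$ is then a morphism $Z\to B_Z$ onto a regular curve of geometric genus $g$.

\begin{lemma}\label{conic}
If moreover $K_Z$ is not pseudo-effective, the generic fibre of $Z\to B_Z$ is a smooth conic, and $\chi(\calO_Z)=\chi(\calO_{B_Z})$.
\end{lemma}

\begin{proof}
We may assume that $Z$ is a Mori fibre space. It maps onto $B_Z$, so its Picard rank is not $1$, and it is a conic bundle. The conics cannot dominate $B_Z$, so the two fibrations coincide. A regular conic with no new constants is smooth since $p\ne 2$. Over each local ring of $B_Z$ it has a regular model $x^2+uy^2+wz^2=0$, with $u$ a unit and $\ord w\le 1$. Hence the first direct image of $\calO_Z$ vanishes.
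\end{proof}

Let $\pi:Y\to Z$ be the normalization of $Z\otimes\kappa_1$. It is finite and flat of degree $p$, and $Y$ is a normal $\bbQ$-factorial surface over $\kappa_1$. Put $H=\pi^*K_Z$. The first formula below is known (see \cite{PW}). What we need in addition is the inequality.

\begin{lemma}\label{chi}
There is an effective Weil divisor $R$ on $Y$ such that $H\sim K_Y+(p-1)R$ and
$$\chi(\calO_Z)-\chi(\calO_Y)\ \ge\ \Phi:=\frac{p-1}{12}\bigl(3R\cdot H-(2p-1)R^2\bigr).$$
If $R=0$, then $Y=Z\otimes\kappa_1$.
\end{lemma}

\begin{proof}
At a point of codimension one, $\calO_Y$ is generated over $\calO_Z$ by a uniformizer or by a lift of a generator of the residue field. So, outside a finite set, locally $\calO_Y=\calO_Z[s]/(s^p-z)$. There $\Omega_{Y/Z}$ is invertible, and we let $R$ be the divisor of its section $d(t^{1/p})$. If $R=0$, then $t^{1/p}$ generates $\calO_Y$ in codimension one, and the Cohen--Macaulay surface $Z\otimes\kappa_1$ is normal.

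Let $\calE=\pi_*\calO_Y$. Outside the same finite set, the algebra $\pi^*\calE$ is locally $\calO_Y[\epsilon]/(\epsilon^p)$, where $\epsilon=s\otimes1-1\otimes s$. The powers of the ideal $(\epsilon)$ of the diagonal filter it, with quotients
$$\Omega_{Y/Z}^{\otimes j}=\calO_Y(jR),\qquad j=0,\dots,p-1.$$
The last of these is the annihilator of $(\epsilon)$, which by duality is $\omega_{Y/Z}^{-1}$. This gives the formula for $H$.

The absolute Frobenius of $Z$ factors as $\Fr=\pi\psi$ with $\psi:Z\to Y$. Let $D=\psi^*R$, so that $\pi^*D=pR$. Pull back the filtration by $\psi$ and extend it to a filtration of $\Fr^*\calE$ by saturated subsheaves. The quotients have the form $\calO_Z(jD)\otimes I_j$, with ideals $I_j$ of finite colength. Therefore
$$p\,c_1(\calE)=\sum_{j=0}^{p-1}jD,\qquad p^2\ch_2(\calE)\le\frac12\sum_{j=0}^{p-1}j^2D^2 .$$
With our conventions $D\cdot K_Z=pR\cdot H$ and $D^2=p^2R^2$. Substituting in the Riemann--Roch formula
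$$p\chi(\calO_Y)=\chi(Z,\calE)=p\chi(\calO_Z)-\tfrac12c_1(\calE)\cdot K_Z+\ch_2(\calE),$$
we obtain the inequality.
\end{proof}

Let $\tilde Y$ be the minimal resolution of $Y$. We have $\chi(\calO_Y)\ge\chi(\calO_{\tilde Y})$. The exceptional curves of $\tilde Y\to Y$ are mapped to points of $Z$, so by Lemma \ref{alb} the Albanese map contracts them.

\begin{lemma}\label{phi}
Assume that $K_Z$ is nef.
\begin{itemize}
\item[(i)] If $K_{\tilde Y}$ is pseudo-effective, then $\Phi\ge 0$, with equality only if $R\cdot H=R^2=0$.
\item[(ii)] If $K_{\tilde Y}$ is not pseudo-effective and $S$ is ruled over a curve of genus $g\ge 2$, then $\chi(\calO_Z)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) This is clear if $R^2\le 0$. Let $R^2>0$. Then $H\not\equiv0$, so $R\cdot H>0$ by the Hodge index theorem. Since $H^2=H\cdot K_Y+(p-1)R\cdot H\ge(p-1)R\cdot H$, the same theorem gives $R^2\le R\cdot H/(p-1)$. Hence $\Phi>0$.

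(ii) Let $B'=B_{\tilde Y}$ and $b=h^1(\calO_{B'})\ge g$. The map $\tilde Y\to B'$ factors through $Y$. By Lemma \ref{conic} its generic fibre is a smooth conic, and $\chi(\calO_Y)\ge 1-b$. So it is enough to prove $\Phi>b-1$.

Let $B$ be the normalization of $B'_{\bar\kappa}$. Take for $S$ the minimal resolution of the normalization of $\tilde Y\times_{B'}B$, and let $\Gamma$ be a fibre of $S\to B$. We pull back $H,K_Y,R$ to $S$, keeping the notation. Normalizations and minimal resolutions only decrease the canonical class, so
$$K_Y\equiv K_{S/B}+(2b-2)\Gamma+\text{(an effective $\bbQ$-divisor)},\qquad K_Y\cdot\Gamma=-2.$$

Every nef $\bbQ$-divisor $N$ on $S$ with $N\cdot\Gamma=1$ satisfies $(K_{S/B}+N)\cdot N\ge 0$. Indeed, on a $\bbP^1$-bundle this number is $0$. When we contract a $(-1)$-curve $E$ in a fibre, $N$ stays nef and the number drops by $\mu-\mu^2$, where $\mu=N\cdot E\in[0,1]$. Thus the function
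$$Q(N)=(K_Y+N)\cdot N=(N+\tfrac12K_Y)^2-\tfrac14K_Y^2$$
is at least $2b-2$ on such divisors.

Let $a=R\cdot\Gamma\in\bbZ$ and $e=H\cdot\Gamma=(p-1)a-2$. As $H$ is nef, $a\ge 1$ and $e>0$. We have
$$\frac Ra+\frac{K_Y}2\equiv\frac e{e+2}\Bigl(\frac He+\frac{K_Y}2\Bigr).$$
The class in brackets is orthogonal to $\Gamma$, so its square is $\le 0$. It follows that $Q(R/a)\ge Q(H/e)\ge 2b-2$, whence
\begin{equation}\label{adj}
K_Y\cdot R+R^2/a\ge 2b-2 .
\end{equation}
Now
$$\frac{12\,\Phi}{p-1}=3K_Y\cdot R+(p-2)R^2=2K_Y\cdot R+R\cdot H-R^2 .$$
If $R^2\ge 0$, the middle expression is at least $3(2b-2)$, by \eqref{adj} and $p\ge 5$. If $R^2<0$, the last one is at least $2(2b-2)$. So $\Phi\ge(p-1)(b-1)/3>b-1$.
\end{proof}

We now alternate base change with passage to a minimal model (compare \cite{CWZ}, Construction 3.2). Part (i) of the result is a counterpart, over $k(t)$, of the positivity of $\chi(\calO)$ proved in \cite{Gu}.

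\begin{proposition}\label{regular}
Assume that $\chi(\calO_Z)\le 0$.
\begin{itemize}
\item[(i)] If $S$ is ruled over a curve of genus $\ge 2$, the generic fibre of $Z\to B_Z$ is a smooth conic.
\item[(ii)] If $S$ is birational to an abelian surface with no Galois-stable elliptic subgroup, then $Z$ is birational over $\kappa$ to a torsor under an abelian surface.
\end{itemize}
\end{proposition}

\begin{proof}
In case (ii) the class $K_Z$ is pseudo-effective, and in case (i) we may assume so by Lemma \ref{conic}. Let $Z_0$ be a regular model with nef canonical class. Given $Z_i$ over $\kappa_i$, form $Y_i$, $\tilde Y_i$ and $\Phi_i$ as above. As long as $K_{\tilde Y_i}$ is pseudo-effective, let $Z_{i+1}$ be a regular model of $\tilde Y_i$ with nef canonical class. Then
$$\chi(\calO_{Z_i})-\chi(\calO_{Z_{i+1}})\ge\Phi_i\ge 0.$$
For large $i$ the surface $Z\otimes\kappa_i$ has a smooth projective model. So in case (i) the process stops at some $Z_i$, and Lemma \ref{phi}(ii) gives $\chi(\calO_Z)\ge\chi(\calO_{Z_i})>0$, a contradiction.

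In case (ii) the process does not stop, and for large $i$ the surface $Z_i$ is a torsor under an abelian surface. Hence all $\Phi_i$ vanish. Suppose that $Z_{i+1}$ is such a torsor; we show that $Z_i$ is one too. Drop the index from $Y_i$. The Albanese map is a birational morphism $\mu:Y\to Z_{i+1}$, and $K_Y$ is represented by an effective divisor whose support is the whole exceptional locus of $\mu$. By Lemma \ref{phi}(i), $R\cdot H=R^2=0$, and so $R\cdot K_Y=0$.

If $R\ne0$, the Hodge index theorem shows that $R$ is numerically a positive multiple of $H$. So $R$ is nef, and it is orthogonal to all exceptional curves of $\mu$. Then $\mu_*R$ is a nonzero effective divisor with square zero. Geometrically its support is a union of cosets of a single elliptic subgroup, which is Galois-stable, contrary to the assumption. Thus $R=0$. Then $K_Y\sim H$ is nef, $\mu$ is an isomorphism, and $Z_i\otimes\kappa_{i+1}=Y=Z_{i+1}$. So $Z_i$ is a torsor under an abelian surface.
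\end{proof}

\section{Pencils of abelian surfaces}\label{abelian}

\begin{proposition}\label{torsion}
Let $T$ be a torsor under an abelian surface $A$ over $\kappa=k(t)$. If $\kappa(T)$ is the function field of a separably rationally connected threefold, then $A(\kappa)$ has no point of order $p^3$.
\end{proposition}

Suppose that $P$ is such a point. Choose a smooth projective threefold $X$ with a morphism $f:X\to\bbP^1$ whose generic fibre is $T$. Let $F$ be a fibre and $C$ a general very free curve on $X$.

Let $B\to\bbP^1$ be a finite cover by a smooth curve over which $A$ has semistable reduction, and let $\lambda$ be the line bundle of invariant $2$-forms on the N\'eron model over $B$. The stable height $h(A)=\deg\lambda/\deg(B/\bbP^1)$ does not depend on $B$, and it is nonnegative for every abelian variety (\cite{FC}, V.2). We will show that both $h(A)<2$ and $h(A)\ge 2$.

\begin{lemma}\label{upper}
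We have $h(A)<2$.
\end{lemma}

\begin{proof}
Enlarging $B$, possibly inseparably, we may assume that $T$ has a $k(B)$-point and that the normalization $X'$ of $X\times_{\bbP^1}B$ has reduced fibres (\cite{dJ}, Lemma 2.13). The smooth locus of $f':X'\to B$ then has complement of codimension $\ge2$. It maps birationally to the N\'eron model, by the N\'eron mapping property. Writing $\nu$ for the map $X'\to X$, we get nonzero maps
$$f'^*\lambda\longrightarrow\omega_{X'/B}\longrightarrow\nu^*\omega_{X/\bbP^1},$$
the second of which comes from the normalization. Pushing forward the divisor of the composition, we see that $K_X+(2-h(A))F$ is $\bbQ$-linearly equivalent to an effective $\bbQ$-divisor. Now intersect with $C$.
\end{proof}

For a place $v$ of $\kappa$ let $\kappa_v$ be the completion, and extend $v$ to $\bar\kappa_v$ so that $v(\kappa_v^*)=\bbZ$. Let $I=\Aut(\bar\kappa_v/\kappa_v)$ and let $W\subset I$ be the wild inertia group. Denote by $A^+\subset A(\bar\kappa_v)$ the group of points of the formal group of the semistable model.

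There is a smallest separable extension $\kappa_v'$ of $\kappa_v$ over which $A$ is semistable. It is Galois; let $\Delta$ be its group and $e_v=|\Delta|$. If $r$ is the toric rank of the reduction, $\Delta$ acts faithfully on the sum of the three graded pieces of the $\ell$-adic Tate module. They have ranks $r,4-2r,r$, and the characteristic polynomials on each piece are integral (\cite{SGA}, IX, \S4). So the elements of $\Delta$ have order at most $12$. By Schur's bound (see \cite{Se}), $e_v$ divides $2^7\cdot3^2\cdot5$. Hence either $\kappa'_v$ is tame and $e_v\le 12$, or $p=5$, the wild part of $\Delta$ has order $5$, and $e_v\le 60$.

\begin{lemma}\label{place}
There is a place $v$ at which either $pP\in A^+$ and $e_v\le 12$, or $P\in A^+$ and $e_v\le 60$.
\end{lemma}

\begin{proof}
Suppose that some $\kappa'_v$ is wild. An element of order $5$ in $\Delta$ has irreducible characteristic polynomial, so $r=0$, and the reduction is an abelian surface with an action of $\bbZ[\zeta_5]$. Its $5$-adic Tate module is a $\bbZ_5[\zeta_5]$-module which is free of rank at most $2$ over $\bbZ_5$, hence zero. So $P\in A^+$.

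Now assume that all $\kappa_v'$ are tame. A smooth projective model of $T/\la P\ra$ over $\bbP^1$ is separably rationally connected, hence simply connected. So the \'etale cover $T/\la pP\ra\to T/\la P\ra$ ramifies over this model. By \cite{KS}, Proposition 4.1, it ramifies on the normalization of some curve meeting the fibres over which it is \'etale. Such a curve dominates $\bbP^1$. At a point of ramification the inertia group maps onto $\la P\ra/\la pP\ra$, hence onto $\la P\ra$. So there are a place $v$, a point $z\in T(\bar\kappa_v)$ and an element $w\in W$ with
$$w(z)=z+P.$$

The group $W$ acts trivially on $\bar A=A(\bar\kappa_v)/A^+$. Indeed, $W$ fixes $\kappa'_v$. By Raynaud's uniformization over this field (\cite{FC}, Chapters II and III), $A(\bar\kappa_v)$ is generated by the integral points of the semi-abelian model and the image of a split torus. And $W$ acts trivially on $k$ and on $\bar\kappa_v^*$ modulo $1$-units.

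Therefore $W$ acts on the $\bar A$-torsor $T(\bar\kappa_v)/A^+$ by translations, through an $I$-equivariant homomorphism $\xi:W\to\bar A$. Its image $M$ is a finite $p$-group, and the class $\bar P$ lies in $M^I$. Since $I/W$ has order prime to $p$, there is an equivariant projection $M\to M^I$, and its composition with $\xi$ extends to a homomorphism $\theta:I\to M^I$. The image of $\theta$ contains $\bar P$.

Suppose that $p\bar P\ne0$. Then a quotient of $\theta$ defines a cyclic extension $E/\kappa_v$ of degree $p^2$. If $L/\kappa_v$ is finite separable and $T(L)\ne\emptyset$, then $\xi$ vanishes on the wild inertia group of $L$. So $\theta$ vanishes on the Galois group of $L$, that is, $E\subset L$. The lower ramification groups $G_0=G_1$ of $E/\kappa_v$ are cyclic of order $p^2$, and $G_2\neq1$ because $G_1/G_2$ is killed by $p$. So the exponent of the different is at least $2(p^2-1)+(p-1)>2p^2$.

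The rational curve $C$ maps separably to $\bbP^1$, say with degree $d$, and gives a point of $T$ over $k(C)$. Thus all completions of $k(C)$ over $v$ contain $E$, and the different of this map has degree greater than $2d$. By the Hurwitz formula that degree is $2d-2$. This contradiction shows that $pP\in A^+$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{torsion}]
Fix $v$ as in Lemma \ref{place}. For a nonzero point $Q$ of the formal group let $v(Q)$ be the least valuation of its coordinates. If $Q$ is defined over $\kappa'_v$, then $v(Q)\ge 1/e_v$. Homomorphisms do not decrease $v(Q)$, and $v(pQ)\ge p\,v(Q)$ because multiplication by $p$ factors through Frobenius.

Let $A_j=A/\la p^{3-j}P\ra$ for $0\le j\le 3$. The \'etale isogeny $A_j\to A_{j+1}$ has kernel generated by the image $Q_j$ of $p^{2-j}P$. It induces an injection of the bundles of invariant $1$-forms on the N\'eron models over $B$, so $h(A_j)\ge h(A_{j+1})$.

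Suppose that $Q_j$ lies in the formal group. At a point of $B$ over $v$, with local ring $\calO$, the cokernel of this injection surjects onto the cotangent module at zero of the closure of $\la Q_j\ra$. By \cite{TO} this closure is $\operatorname{Spec}\calO[x]/(x^p-c^{p-1}x)$ with $v(c)=v(Q_j)$, and its cotangent module is $\calO/(c^{p-1})$. Summing over the points above $v$, we get
$$h(A_j)-h(A_{j+1})\ge(p-1)v(Q_j).$$
Since $h(A_3)\ge0$, the two cases of Lemma \ref{place} give respectively
$$h(A)\ge\frac{(p-1)(p+1)}{12}\ge2,\qquad h(A)\ge\frac{(p-1)(p^2+p+1)}{60}>2 .$$
Both contradict Lemma \ref{upper}.
\end{proof}

\section{Elements of order $p^4$}
We can now prove Theorem \ref{src}. Suppose that $\sigma$ is a birational automorphism of $X$ of order $p^4$. Take $t$ and $Z$ as in Proposition \ref{pencil}, and let $\kappa=k(t)$. The element $\rho=\sigma^p$ fixes $t$, so it is a birational automorphism of $Z$ over $\kappa$ of order $p^3$.

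Let $\Lambda$ be the perfect closure of $\kappa$ and let $S$ be a resolution of $Z_\Lambda$. The field $\Lambda(S)$ is purely inseparable over $k(X)$, so it satisfies $(*)$. The direct image of $\omega_S$ embeds in $\omega_{Z_\Lambda}$, so $p_g(S)\le1$. Thus Proposition \ref{two} applies. In both of its cases $q(S)\ge2$, and Lemma \ref{alb} gives
$$\chi(\calO_Z)=1-h^1(\calO_Z)+h^0(\omega_Z)\le 0 .$$

In the abelian case, Proposition \ref{regular}(ii) shows that $Z$ is birational to a torsor under an abelian surface $A$ over $\kappa$. The translation $\rho$ is defined over $\kappa$, so it is given by a point of order $p^3$ in $A(\kappa)$. This contradicts Proposition \ref{torsion}.

In the ruled case, Proposition \ref{regular}(i) shows that $k(X)$ is the function field of a smooth conic over the field $E=\kappa(B_Z)$. This field is the intersection of $k(X)$ with the function field of the Albanese curve of $S$. Since $\sigma$ preserves $\kappa$, it preserves $E$. The extension $k(X)/E$ is separable, so $E$ is the function field of a separably rationally connected surface over $k$, that is, of a rational surface. By \cite{D1}, Theorem 1, the element $\sigma^{p^2}$ acts trivially on $E$. It is therefore an automorphism of order $p^2$ of a smooth conic, which is impossible.

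This proves Theorem \ref{src}. Applying it to $\bbP^3$, and using the translation on Witt vectors of length $3$ for existence, we obtain Theorem \ref{main}.

\begin{remark}
The restriction $p\ge5$ is essential to the method. For $p=2$ Theorem \ref{surf} is false, since there is an elliptic K3 surface with a section of order $8$ \cite{IL}. For $p=3$ the Igusa curve of level $9$ is rational, and the estimates in Lemmas \ref{general} and \ref{phi}(ii) no longer suffice. We do not know whether $\Cr_3(k)$ contains an element of order $16$ in characteristic $2$, or of order $81$ in characteristic $3$.
\end{remark}

\begin{thebibliography}{CWZ}
\bibitem[Ba]{Ba} L. B\u adescu, \emph{Algebraic surfaces}, Springer, 2001.
\bibitem[CR]{CR} A. Chatzistamatiou and K. R\"ulling, \emph{Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory \textbf{5} (2011).
\bibitem[CWZ]{CWZ} J. Chen, C. Wang and L. Zhang, \emph{Effective nonvanishing of $K$-trivial regular surfaces over imperfect fields}, arXiv:2610.09542.
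\bibitem[CP]{CP} V. Cossart and O. Piltant, \emph{Resolution of singularities of threefolds in positive characteristic}, I, J. Algebra \textbf{320} (2008); II, J. Algebra \textbf{321} (2009).
\bibitem[De]{De} O. Debarre, \emph{Vari\'et\'es rationnellement connexes}, S\'eminaire Bourbaki, Ast\'erisque \textbf{290} (2003).
\bibitem[dJ]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996).
\bibitem[D1]{D1} I. Dolgachev, \emph{On elements of order $p^s$ in the plane Cremona group over a field of characteristic $p$}, Tr. Mat. Inst. Steklova \textbf{264} (2009), 55--62; arXiv:0811.1390.
\bibitem[D2]{D2} I. Dolgachev, \emph{Finite subgroups of the plane Cremona group}, Adv. Stud. Pure Math. \textbf{60} (2010), 1--49.
\bibitem[Ek]{Ek} T. Ekedahl, \emph{Canonical models of surfaces of general type in positive characteristic}, Publ. Math. IH\'ES \textbf{67} (1988).
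\bibitem[FC]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem[Go]{Go} B. Gouthier, \emph{Infinitesimal rational actions}, arXiv:2312.01765.
\bibitem[Gu]{Gu} Y. Gu, \emph{On algebraic surfaces of general type with negative $c_2$}, Compos. Math. \textbf{152} (2016); arXiv:1412.0256.
\bibitem[Ig]{Ig} J. Igusa, \emph{On the algebraic theory of elliptic modular functions}, J. Math. Soc. Japan \textbf{20} (1968).
\bibitem[IL]{IL} H. Ito and C. Liedtke, \emph{Elliptic K3 surfaces with $p^n$-torsion sections}, J. Algebraic Geom. \textbf{22} (2013); arXiv:1003.0144.
\bibitem[KS]{KS} M. Kerz and A. Schmidt, \emph{On different notions of tameness in arithmetic geometry}, Math. Ann. \textbf{346} (2010); arXiv:0807.0979.
\bibitem[Ke]{Ke} J. Keum, \emph{Orders of automorphisms of K3 surfaces}, Adv. Math. \textbf{303} (2016); arXiv:1203.5616.
\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
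\bibitem[PW]{PW} Zs. Patakfalvi and J. Waldron, \emph{Singularities of general fibers and the LMMP}, Amer. J. Math. \textbf{144} (2022).
\bibitem[Se]{Se} J.-P. Serre, \emph{Bounds for the orders of the finite subgroups of $G(k)$}, in: Group representation theory, EPFL Press, 2007.
\bibitem[SGA]{SGA} A. Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 I)}, Lecture Notes in Math. \textbf{288}, Springer, 1972.
\bibitem[Ta]{Ta} H. Tanaka, \emph{Minimal model program for excellent surfaces}, Ann. Inst. Fourier \textbf{68} (2018).
\bibitem[TO]{TO} J. Tate and F. Oort, \emph{Group schemes of prime order}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{3} (1970).
\end{thebibliography}

\end{document}
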